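\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dist}{\mathrm{dist}}
\renewcommand{\labelenumi}{(\theenumi)}

\title{{\Large {\bf Effective resistance and the optimal time \\
of quantum search on graphs and crystal lattices}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent{\bf Abstract}.
We determine how long a quantum walker that moves only along edges needs to search a graph.
First, for every finite graph and every family of possible marked sets, we show that the optimal
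detection time is, up to absolute constants, the square root of an effective resistance minimized
over the conductances of the edges. A weighted Szegedy walk is therefore always optimal.
Secondly, we deduce that searching the two-dimensional grid with $N$ vertices takes
$\Omega(\sqrt{N\log N})$ steps. This matches the known algorithms and answers a question of
Aaronson and Ambainis, under each of their three notions of locality.
Finally, we obtain the leading constant on the tori of every two-dimensional crystal lattice.
Finding a unique marked vertex with probability $p$ takes
$(\arcsin\sqrt p+o(1))\sqrt{\alpha N\ln N/(2\pi)}$ steps, where $\alpha$ is the largest area per
vertex of a periodic drawing of the lattice with edges of length at most one.
\end{small}

\section{Introduction}
Grover's algorithm \cite{Gr} finds one marked item among $N$ with $O(\sqrt N)$ queries.
This is optimal \cite{BBBV}, and so is its leading constant \cite{Za}.
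Benioff \cite{Ben} observed that the speed-up is in doubt if the items are laid out in space and a
walker must travel between them. Aaronson and Ambainis \cite{AA} formulated this as search on a graph.
They showed that the $d$-dimensional grid with $N$ vertices can still be searched in $O(\sqrt N)$
steps when $d\geq 3$. For $d=2$ their algorithm loses a power of $\log N$, and they left open
whether a loss is necessary.
Quantum walks lowered the time to $O(\sqrt N\log N)$ \cite{AKR,CG}, and then to
$O(\sqrt{N\log N})$, first for detecting a marked vertex \cite{Sze} and later for finding it
\cite{Tu,MNRS}. Logarithmic factors also appear on other two-dimensional crystal lattices \cite{CGe}.
To our knowledge, the best lower bound valid for all local algorithms has remained $\Omega(\sqrt N)$.

In this paper we show that $\sqrt{N\log N}$ is the correct order (Theorem~\ref{grid}), and we
solve the corresponding problem on every graph.
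Let $s$ be the starting vertex and $\cM$ the family of sets that may be marked.
Distribute one unit of conductance over the edges so as to minimize the largest effective
resistance between $s$ and a member of $\cM$, and call this minimum $\cR$.
Then the optimal number of steps lies between $\sqrt{\cR}/5$ and $6\sqrt{\cR}$
(Theorem~\ref{main}). The lower bound allows arbitrary memory, arbitrary dependence on time and
position, and free queries at the vertex that the walker occupies.

Our upper bounds use the formalism from the analysis of the twisted Szegedy walk by Higuchi, Konno, Sato and Segawa
\cite{HKSS}. They split the state space, by means of two boundary operators, into a part inherited
from functions on the vertices and a part made of flows. They also reduce a walk on a crystal
lattice to walks on the quotient graph twisted by $1$-forms.
In the search problem, a flow from $s$ to the marked set is a stationary state that an algorithm
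can detect. A function vanishing on the marked set produces an inherited state, which turns at a
rate fixed by its Dirichlet energy.
Our main observation is that such functions constrain \emph{every} local algorithm, and not only
the Szegedy walk. Multiplication by the function removes all dependence on the marks, and the only
error is the first-order effect of twisting the moves by its differential
(Proposition~\ref{compare}). Flows and functions are dual to each other, so the two bounds meet.

Several ingredients come from earlier work.
The algorithm behind the upper bound in Theorem~\ref{main} is Belovs's electric network walk
\cite{Bel}; we include a short proof.
The closest lower bound we know is that of Magniez, Nayak, Richter and Santha \cite{MNRS}, who
show that a walk built on reflections gives exactly a quadratic speed-up over an associated
classical chain. It concerns the hitting time of such walks, not general algorithms.
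Comparing a marked run with the unmarked run is the hybrid or adversary method \cite{BBBV,Am}, and
angles are used for sharp constants in \cite{Za,DH}. What we add to that method is a weight
depending on the position of the walker.
The logarithmic test function is familiar from recurrence of networks \cite{LP} and from proofs of
the Mermin--Wagner theorem \cite{Pf}. Minimization of resistances over conductances is studied as
a convex problem in \cite{GBS}.

On two-dimensional crystal lattices we also find the leading constant (Theorem~\ref{sharp}).
On the square lattice, success probability $1-o(1)$ needs $(1+o(1))\sqrt{(\pi/8)N\ln N}$ steps, and
that many suffice. The optimal algorithm there is the walk of Ambainis, Kempe and Rivosh \cite{AKR},
followed by a search near the measured position, an idea taken from \cite{ABNOR}.
Thus their walk is asymptotically optimal in the plane in the same sense as Grover's algorithm is
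for unstructured search. All our results concern a single walker on a known graph, as in \cite{AA}.

The material is arranged in three sections.
Section~2 defines local algorithms and expresses their optimal time by resistances.
Section~3 treats crystal lattices through the Fourier transform.
In Sect.~4 we compute the constants for the square, triangular and hexagonal lattices, and we apply
the results to edge-transitive graphs and to irregular graphs of a given dimension.

\section{Local search on graphs}
\subsection{Definition of the local algorithms}
Let $G=(V,E)$ be a finite connected graph without loops, with $N\geq2$ vertices and maximal degree
$\Delta$. Multiple edges are allowed. Each edge gives two arcs, and $D$ is the set of arcs.
An arc $e$ has origin $o(e)$, terminus $t(e)$ and inverse $\bar e$.
We write $B(v,r)$ for the closed ball in the graph distance.
For a function $f$ on $V$ we put $df(e)=f(t(e))-f(o(e))$.

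The state space is $\cH=\bigoplus_{v\in V}\cH_v$, where the finite-dimensional spaces $\cH_v$ are
chosen by the algorithm and include all of its memory. Let $\Pi_v$ be the projection onto $\cH_v$.
A function $f$ acts on $\cH$ as $\sum_v f(v)\Pi_v$.
An operator is \emph{on-site} if it commutes with every $\Pi_v$.
An operator $X$ has \emph{range one} if $\Pi_uX\Pi_v=0$ whenever $u,v$ are distinct and not adjacent.
The following are the locality notions of \cite{AA}, written without reference to a basis.

\begin{definition}
Let $S$ be a unitary operator on $\cH$.
\begin{enumerate}
\item $S$ is C-local if $\cH$ is an orthogonal sum of $S$-invariant blocks of the form
$\mathcal K_u\oplus\mathcal K_v$. Here $u,v$ are adjacent, and $\mathcal K_u\subset\cH_u$ and
$\mathcal K_v\subset\cH_v$ are subspaces, possibly zero.
\item $S$ is Z-local if it has range one.
\item $S$ is H-local if $S=e^{\ii H}$ for a self-adjoint $H$ of range one with $\|H\|\leq\pi$.
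\end{enumerate}
\end{definition}

\begin{definition}\label{alg}
A local algorithm with $n$ steps starting from $s\in V$ consists of the following data.
\begin{enumerate}
\item The initial state: a unit vector $\Psi\in\cH_s$.
\item The moves: C-local unitaries $S_1,\dots,S_n$.
\item The coins: unitaries $C_{j,v}(0)$, $C_{j,v}(1)$ on $\cH_v$ for $0\leq j\leq n$ and $v\in V$.
\item The output: a projective measurement whose projections are on-site.
\end{enumerate}
If $M\subset V$ is marked, we put $C_j^M=\bigoplus_vC_{j,v}(\mathbf 1_M(v))$ and
\[ \Psi^M_0=C_0^M\Psi,\qquad \Psi_j^M=C^M_jS_j\Psi^M_{j-1}\quad(1\leq j\leq n). \]
The output is obtained by measuring $\Psi^M_n$.
\end{definition}

Moves are C-local unless we say otherwise.
Intermediate on-site measurements and random choices can be included by storing their outcomes in
the memory.

\begin{remark}
In \cite{AA} a step is a query at the current vertex followed by a local unitary.
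A query is a particular coin, so our lower bounds hold in that model.
Conversely, a coin can be realized by a query, an on-site unitary and a second query.
Hence the algorithms constructed below run in that model with a constant factor more steps.
\end{remark}

Let $\cM$ be a nonempty family of nonempty subsets of $V\smallsetminus\{s\}$.
An algorithm \emph{detects} $\cM$ if it accepts with probability at least $2/3$ for each $M\in\cM$,
and with probability at most $1/3$ for $M=\emptyset$.
Let $Q(G,s,\cM)$ be the least number of steps of such an algorithm.
Excluding $s$ from the marked sets loses nothing, since $s$ can be inspected without moving.

A \emph{conductance} is a function $c:E\to[0,\infty)$, which we also regard as a function on $D$.
Put
\begin{gather*}
|c|=\sum_{e\in E}c(e),\qquad \cE_c(f)=\sum_{e\in E}c(e)\,|df(e)|^2,\\
\cF_M=\{f:V\to[0,1]\;;\; f(s)=1,\ f|_M=0\}.
\end{gather*}
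By the Dirichlet principle \cite[Chap.~2]{LP}, the effective resistance $R_c(s,M)$ is the
reciprocal of $\min_{f\in\cF_M}\cE_c(f)$. This minimum is continuous and concave in $c$.

\begin{definition}
The search resistance is
\[ \cR(G,s,\cM)=\min_{|c|=1}\ \max_{M\in\cM}R_c(s,M). \]
\end{definition}

We have $\cR\geq1$, because $\cE_c(f)\leq|c|$ for $f\in\cF_M$.
When $\cM$ consists of all nonempty subsets of $V\smallsetminus\{s\}$, we write $Q(G,s)$ and
$\cR(G,s)$. Enlarging $M$ lowers $R_c(s,M)$, so the singletons alone give the same value $\cR(G,s)$.

\subsection{Spectral map of the Szegedy walk with marked vertices}
Let $c$ be strictly positive and $M\subsetneq V$.
We use either $D'=D$ or $D'=D\cup\{e_0\}$. In the second case $e_0$ is an extra half-edge with
$o(e_0)=s$ and conductance $c(e_0)=c_0>0$. Put
\[ m(v)=\sum_{e\in D':\,o(e)=v}c(e),\qquad \|h\|_m^2=\sum_vm(v)|h(v)|^2. \]
The shift on $\ell^2(D')$ is given by $S\delta_e=\delta_{\bar e}$ for $e\in D$ and
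$S\delta_{e_0}=-\delta_{e_0}$.
Following \cite{HKSS}, we define boundary operators
$d_A,d_B:\ell^2(D')\to\ell^2(V\smallsetminus M)$ by
\[ (d_A\psi)(v)=\sum_{e:\,o(e)=v}\sqrt{c(e)/m(v)}\;\psi(e),\qquad d_B=d_AS. \]
Then $d_Ad_A^*=I$. The coin, the time evolution and the discriminant are
\[ C=2d_A^*d_A-I,\qquad U=SC,\qquad T=d_Ad_B^*. \]
With $\cH_v=\mathrm{span}\{\delta_e:o(e)=v\}$, the shift is C-local.
The coin is on-site: it is a fixed reflection at an unmarked vertex and $-I$ at a marked one.
So one application of $U$ costs one step.

The next proposition is the part of the spectral map of \cite{Sze,HKSS} that we need.
See \cite{SS} for an abstract form of that map.

\begin{proposition}\label{map}
\begin{enumerate}
\item Flows: if $d_A\psi=0$ and $S\psi=-\psi$, then $U\psi=\psi$.
\item Inherited part: let $D'=D$ and $M\neq\emptyset$.
Let $h\geq0$ minimize $\cE_c$ among the functions with $h|_M=0$ and $\|h\|_m=1$.
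Write $\nu=\cE_c(h)=1-\cos\phi$ with $0<\phi\leq\pi/2$, and put
\[ \rho(e)=\sqrt{c(e)}\,h(o(e)),\qquad \gamma(e)=\sqrt{c(e)/(2\nu)}\;dh(e). \]
Then $\rho$ and $\gamma$ are unit vectors, and for all $n\geq0$,
\begin{equation}\label{rotation}
\|U^n\rho-\cos(n\phi)\rho-\sin(n\phi)\gamma\|\leq\phi/2 .
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
In (1) we have $C\psi=-\psi$, and so $U\psi=-S\psi=\psi$.

In (2), a nonnegative minimizer exists because $\cE_c(|h|)\leq\cE_c(h)$.
Connectedness gives $\nu>0$, and testing with a multiple of $\delta_v$ gives $\nu\leq1$.
For any real $h$ vanishing on $M$, put $\xi=\sqrt m\,h$ and $\rho=d_A^*\xi$. Then
\[ \|\xi\|=\|\rho\|=\|h\|_m,\qquad
\langle\xi,(I-T)\xi\rangle=\tfrac12\|S\rho-\rho\|^2=\cE_c(h). \]
So the minimizer satisfies $T\xi=(\cos\phi)\xi$.
The identities $Ud_A^*=d_B^*$ and $Ud_B^*=2d_B^*T-d_A^*$ now give
$U\rho=S\rho$ and $U^2\rho=2(\cos\phi)U\rho-\rho$. Consequently
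\[ U^n\rho=\cos(n\phi)\rho+\sin(n\phi)\rho',\qquad \rho'=\frac{S\rho-(\cos\phi)\rho}{\sin\phi}, \]
where $\rho'$ is a unit vector orthogonal to $\rho$. Finally,
\[ \gamma=\frac{S\rho-\rho}{2\sin(\phi/2)}=\cos(\phi/2)\rho'-\sin(\phi/2)\rho, \]
so $\|\gamma\|=1$ and $\|\gamma-\rho'\|\leq\phi/2$.
\end{proof}

\begin{proposition}[after Belovs \cite{Bel}]\label{upper}
We have $Q(G,s,\cM)\leq6\sqrt{\cR(G,s,\cM)}$.
\end{proposition}
\begin{proof}
By continuity, choose a strictly positive $c$ on $E$ with $|c|=1$ and
$R:=\max_{M\in\cM}R_c(s,M)\leq\frac43\cR$.
Attach the half-edge with $c_0=1/(4R)$, and let $n=\lceil\sqrt{27R}\,\rceil$.
The algorithm starts from $\delta_{e_0}$ with a counter in the uniform superposition of
$0,\dots,n-1$. It applies $U^l$ when the counter has the value $l$, and it accepts if the counter
is then found in its initial state. This takes $n-1\leq6\sqrt{\cR}$ steps.
The probability of acceptance is $\|\Lambda\delta_{e_0}\|^2$, where $\Lambda=n^{-1}\sum_{l<n}U^l$.

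Suppose $M\in\cM$, and let $J$ be the unit electric current from $s$ to $M$.
Put $\psi(e)=J(e)/\sqrt{c(e)}$ on $D$ and $\psi(e_0)=-1/\sqrt{c_0}$.
Then $S\psi=-\psi$, and Kirchhoff's node law says that $d_A\psi=0$.
By Proposition~\ref{map}~(1), $\Lambda^*\psi=\psi$. Therefore
\[ \|\Lambda\delta_{e_0}\|^2\geq\frac{|\psi(e_0)|^2}{\|\psi\|^2}
=\frac{4R}{4R+2R_c(s,M)}\geq\frac23 . \]

Suppose $M=\emptyset$, and put $\eta=d_A^*\sqrt m$, that is, $\eta(e)=\sqrt{c(e)}$ on $D'$.
Then $C\eta=\eta$, so $(I-U)\eta=2\sqrt{c_0}\,\delta_{e_0}$. Since $\|\eta\|^2=2+c_0$ and $R\geq1$,
\[ \|\Lambda\delta_{e_0}\|^2=\frac{\|(I-U^n)\eta\|^2}{4n^2c_0}\leq\frac{8R+1}{n^2}\leq\frac13 .
\qedhere \]
\end{proof}

\subsection{Twisting a local algorithm by exact $1$-forms}
For the shift on $\ell^2(D)$ and a real function $f$, we have
\[ (e^{\ii\tau f}Se^{-\ii\tau f}\psi)(e)=e^{-\ii\tau\,df(e)}\psi(\bar e). \]
This is the twisted shift of \cite{HKSS} for the $1$-form $\tau\,df$, and its derivative at
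$\tau=0$ is $\ii[f,S]$. The same commutator makes sense for any move.
We estimate it for many functions at once.

\begin{definition}
A test family is a finite list of triples $(\mu_i,M_i,f_i)$, where $\mu_i\geq0$, $\sum_i\mu_i=1$,
$M_i\subset V$, and $f_i:V\to[0,1]$ vanishes on $M_i$. The sets $M_i$ may repeat.
Its slope $\lambda\geq0$ is defined by
\[ \lambda^2=\max_{e\in D}\sum_i\mu_i\,df_i(e)^2 . \]
\end{definition}

\begin{lemma}\label{commutator}
Put $\kappa=1$, $\sqrt\Delta$ or $\pi\sqrt\Delta$ according as $S$ is C-local, Z-local or H-local.
For a test family of slope $\lambda$ and every $\psi\in\cH$,
\[ \sum_i\mu_i\|[f_i,S]\psi\|^2\leq\kappa^2\lambda^2\|\psi\|^2 . \]
\end{lemma}
\begin{proof}
Let $S$ be C-local. Each block $\mathcal K_u\oplus\mathcal K_v$ is invariant under $S$ and the
$f_i$, so it is enough to take $\psi$ in one block.
There $f_i$ equals a constant plus $\frac12(f_i(u)-f_i(v))(\Pi_u-\Pi_v)$, and $\Pi_u-\Pi_v$ is unitary.
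Hence $\|[f_i,S]\psi\|\leq|f_i(u)-f_i(v)|\,\|\psi\|$. Squaring and averaging over $i$ proves the claim.

Let $X$ have range one. Then
$\Pi_u[f_i,X]\psi=\sum_{v\sim u}(f_i(u)-f_i(v))\Pi_uX\Pi_v\psi$.
By the Cauchy--Schwarz inequality,
\begin{equation}\label{rangeone}
\sum_i\mu_i\|[f_i,X]\psi\|^2\leq\Delta\lambda^2\sum_{u,v}\|\Pi_uX\Pi_v\psi\|^2
\leq\Delta\lambda^2\|X\|^2\|\psi\|^2 .
\end{equation}
This covers the Z-local case. For the H-local case we use
\[ [f_i,e^{\ii H}]=\ii\int_0^1e^{\ii(1-\tau)H}[f_i,H]e^{\ii\tau H}\,d\tau \]
together with Minkowski's inequality and Eq.~(\ref{rangeone}) for $X=H$.
\end{proof}

Given an algorithm and a test family, we define two vectors in $\bigoplus_i\cH$:
\[ \mathbf X_j=\bigoplus_i\sqrt{\mu_i}\,f_i\Psi_j^{\emptyset},\qquad
\mathbf Y_j=\bigoplus_i\sqrt{\mu_i}\,\Psi_j^{M_i}. \]
The first is built only from the run with no marks. The second collects the marked runs.
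The next statement is the key to all our lower bounds.

\begin{proposition}\label{compare}
Let $\mathbf U_j=\bigoplus_iC_j^{M_i}S_j$, which is unitary. For $1\leq j\leq n$,
\[ \mathbf Y_j=\mathbf U_j\mathbf Y_{j-1},\qquad
\|\mathbf X_j-\mathbf U_j\mathbf X_{j-1}\|\leq\kappa\lambda . \]
Moreover $\|\mathbf X_0-\mathbf Y_0\|^2=\sum_i\mu_i(1-f_i(s))^2$.
\end{proposition}
\begin{proof}
The coins $C_j^{M_i}$ and $C_j^\emptyset$ are on-site, and they agree outside $M_i$.
Since $f_i$ vanishes on $M_i$, we obtain
\begin{equation}\label{intertwine}
f_iC_j^\emptyset=C_j^{M_i}f_i .
\end{equation}
It follows that
\[ f_i\Psi_j^\emptyset=C_j^{M_i}f_iS_j\Psi_{j-1}^\emptyset
=C_j^{M_i}S_j\,f_i\Psi_{j-1}^\emptyset+C_j^{M_i}[f_i,S_j]\Psi_{j-1}^\emptyset . \]
Lemma~\ref{commutator}, applied to the unit vector $\Psi_{j-1}^\emptyset$, bounds the last terms.
The equation for $\mathbf Y_j$ is Definition~\ref{alg}.
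For $j=0$, Eq.~(\ref{intertwine}) gives $f_i\Psi_0^\emptyset=f_i(s)\Psi_0^{M_i}$.
\end{proof}

\begin{lemma}\label{duality}
The least value of $\lambda^2$ over the test families with $M_i\in\cM$ and $f_i\in\cF_{M_i}$ is
$1/\cR(G,s,\cM)$.
\end{lemma}
\begin{proof}
Let $Z\subset\mathbb R^E$ be the convex hull of the compact set of vectors $(df(e)^2)_{e\in E}$ with
$f\in\bigcup_{M\in\cM}\cF_M$. Then $Z$ is compact.
Its points are exactly the vectors $(\sum_i\mu_idf_i(e)^2)_{e\in E}$ of the test families in question.
The minimax theorem for the bilinear function $\sum_ec(e)z(e)$ gives
\[ \min_{z\in Z}\max_{e}z(e)=\max_{|c|=1}\min_{z\in Z}\sum_ec(e)z(e)
=\max_{|c|=1}\min_{M\in\cM}\min_{f\in\cF_M}\cE_c(f)=\frac1{\cR}. \qedhere \]
\end{proof}

\begin{theorem}\label{main}
For every $G$, $s$ and $\cM$,
\[ \tfrac15\sqrt{\cR(G,s,\cM)}\ \leq\ Q(G,s,\cM)\ \leq\ 6\sqrt{\cR(G,s,\cM)} . \]
If Z-local or H-local moves are allowed, the lower bound remains true after division by
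$\sqrt\Delta$ or $\pi\sqrt\Delta$, respectively.
\end{theorem}
\begin{proof}
The upper bound is Proposition~\ref{upper}.
For the lower bound take an algorithm with $n$ steps that detects $\cM$, and an optimal test family
from Lemma~\ref{duality}. Then $\mathbf X_0=\mathbf Y_0$, so Proposition~\ref{compare} gives
\[ \|\mathbf X_n-\mathbf Y_n\|\leq n\kappa/\sqrt{\cR}. \]
Let $\Pi$ be the accepting projection, acting on each summand of $\bigoplus_i\cH$.
We have $\|\Pi\mathbf Y_n\|^2\geq2/3$.
Since $\Pi$ is on-site and $0\leq f_i\leq1$, we also have
$\|\Pi\mathbf X_n\|^2\leq\|\Pi\Psi_n^\emptyset\|^2\leq1/3$. Thus
\[ n\kappa/\sqrt{\cR}\geq\sqrt{2/3}-\sqrt{1/3}>1/5 . \qedhere \]
\end{proof}

\begin{remark}
The bound also holds in continuous time.
Suppose the Hamiltonian is the sum of an operator $H$ of range one with $\|H\|\leq1$, independent
of $M$, and on-site terms of any strength depending on the mark at their own vertex.
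The proof of Lemma~\ref{commutator} gives $\kappa=\tau\sqrt\Delta$ for the move $e^{\ii\tau H}$.
By the Lie product formula, detection needs time at least $\frac15\sqrt{\cR/\Delta}$.
\end{remark}

\subsection{Geometric estimates of the search resistance}
We now answer the question of \cite{AA}. Only the growth of balls is used.

\begin{theorem}\label{grid}
Suppose that $|B(v,r)|\leq Kr^2$ for all $v\in V$ and $r\geq1$, and that $N\geq8K^3$. Then
\[ \cR(G,s)\geq\frac{N\ln N}{144K}. \]
In particular, on the two-dimensional square grid or torus with $N$ vertices,
\[ Q(G,s)=\Theta(\sqrt{N\log N}). \]
The lower bound holds for C-local, Z-local and H-local moves, even if at most one vertex is marked.
It also holds for finding a unique marked vertex with probability $2/3$.
\end{theorem}
\begin{proof}
Let $r=\lfloor N^{1/3}\rfloor$. The set $X=V\smallsetminus B(s,r)$ has at least $N/2$ elements.
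For $x\in X$ take the weight $1/|X|$, the set $\{x\}$ and the function
\[ f_x(v)=\min\Big\{1,\frac{\ln(1+\dist(x,v))}{\ln(1+r)}\Big\}\in\cF_{\{x\}}. \]
Fix an arc $e$. If $df_x(e)\neq0$, then the end $u$ of $e$ nearer to $x$ satisfies $\dist(x,u)<r$, and
\[ |df_x(e)|\leq\frac1{(1+\dist(x,u))\ln(1+r)} . \]
For a fixed $u$, group the vertices $x$ according to $2^l\leq1+\dist(x,u)<2^{l+1}$.
Each group contributes at most $4K$ to $\sum_x(1+\dist(x,u))^{-2}$.
There are at most $1+\log_2r\leq3\ln(1+r)$ relevant groups. Adding over the two ends of $e$, we get
\[ \sum_{x\in X}df_x(e)^2\leq\frac{24K}{\ln(1+r)}\leq\frac{72K}{\ln N}. \]
So $\lambda^2\leq144K/(N\ln N)$, and Lemma~\ref{duality} gives the first claim.

The grid and the torus satisfy the hypothesis with $K=5$, and they have $\Delta\leq4$.
Theorem~\ref{main} for the family of singletons gives the lower bounds for detection.
An algorithm that names the marked vertex becomes a detection algorithm if the walker goes to that
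vertex and inspects it, which costs $O(\sqrt N)$ more steps.
For the upper bound take $c$ constant. With unit conductances all resistances in the grid, and hence
in the torus, are $O(\log N)$ \cite{CRRST}. Therefore $\cR=O(N\log N)$.
\end{proof}

In the other direction, a chaining argument bounds $\cR$ by packing numbers.

\begin{proposition}\label{chaining}
Let $\cM$ be the family of singletons of a nonempty set $X\subset B(s,2^J)\smallsetminus\{s\}$.
Let $n_l$ be the largest size of a subset of $X$ whose points have mutual distances at least $2^l$.
Then
\[ \sqrt{\cR(G,s,\cM)}\leq W:=\sum_{l=0}^J2^{l+1}\sqrt{n_l}. \]
\end{proposition}
\begin{proof}
For $0\leq l\leq J$ let $X_l$ be such a subset of size $n_l$. Thus $X_0=X$.
Put $X_{J+1}=\{s\}$. By maximality, each point of $X_l$ is joined to $X_{l+1}$ by a simple path of
length at most $2^{l+1}$. Choose one such path for each point, and add $n_l^{-1/2}$ to the
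conductance of each of its edges. The resulting conductance satisfies $|c|\leq W$.

Every $x\in X$ is joined to $s$ by a chain of chosen paths $p_0,\dots,p_J$, one from each level.
For $f\in\cF_{\{x\}}$, the Cauchy--Schwarz inequality gives
\[ 1\leq\Big(\sum_l\sum_{e\in p_l}|df(e)|\Big)^2
\leq W\sum_l\sum_{e\in p_l}n_l^{-1/2}df(e)^2\leq W\,\cE_c(f). \]
Hence $R_c(s,\{x\})\leq W$. Normalizing $c$ yields $\cR\leq W^2$.
\end{proof}

\section{Search on two-dimensional crystal lattices}
\subsection{Setting}
Let $G^{(o)}=(V^{(o)},E^{(o)})$ be a finite connected graph, possibly with loops, and let $D^{(o)}$ be
its set of arcs. Let $\hat\theta:D^{(o)}\to\mathbb Z^2$ satisfy $\hat\theta(\bar e)=-\hat\theta(e)$.
The crystal lattice $G_\infty$ has vertex set $\mathbb Z^2\times V^{(o)}$.
For each $y\in\mathbb Z^2$ and $e\in D^{(o)}$ it has an arc from $(y,o(e))$ to
$(y+\hat\theta(e),t(e))$. We assume that $G_\infty$ is connected and has no loops.

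The torus $G_L$ is the quotient of $G_\infty$ by $L\mathbb Z^2$. It has $N=L^2|V^{(o)}|$ vertices.
The lattice is fixed and $L\to\infty$. All estimates are uniform in the starting vertex and in the
marked vertex. The graph distance between $(y,u)$ and $(y',u')$ is comparable to the distance
between $y$ and $y'$ in $(\mathbb Z/L\mathbb Z)^2$, up to multiplicative and additive constants.
So a ball of radius $1\leq r\leq L$ has $\Theta(r^2)$ vertices, and the diameter is $O(L)$.

A \emph{periodic realization} is a map $\Phi(y,u)=Py+\varphi(u)$, where $P$ is an invertible real
$2\times2$ matrix and $\varphi:V^{(o)}\to\mathbb R^2$. It need not be injective.
Its edge vectors are $d\Phi(e)=P\hat\theta(e)+d\varphi(e)$.

\begin{definition}
We put
\[ a=\max\{|\det P|\;;\;|d\Phi(e)|\leq1\text{ for all }e\in D^{(o)}\},\qquad
\alpha=\frac a{|V^{(o)}|}. \]
\end{definition}

Since $G_\infty$ is connected, the constraints bound $P$, and they bound $\varphi$ up to a
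translation. So the maximum is attained, and $0<a<\infty$.
The number $\alpha$ is the largest area per vertex. We shall use
\begin{equation}\label{scales}
\lambda_L^2=\frac{\pi}{aL^2\ln L}=(1+o(1))\frac{2\pi}{\alpha N\ln N},\qquad r=\frac L{(\ln L)^4}.
\end{equation}

\begin{lemma}\label{cutoff}
There are functions $f_x:V(G_L)\to[0,1]$, one for each vertex $x$, and a radius $r'=O(r)$ with the
following properties.
\begin{enumerate}
\item $f_x(x)=0$, and $f_x=1$ outside $B(x,r'-1)$.
\item Translating $x$ translates $f_x$.
\item For every arc $e$ of $G_L$ and every $u\in V^{(o)}$,
\[ \frac1{L^2}\sum_{y\in(\mathbb Z/L\mathbb Z)^2}df_{(y,u)}(e)^2\leq(1+o(1))\lambda_L^2 . \]
\end{enumerate}
\end{lemma}
\begin{proof}
Take a realization $\Phi$ attaining $a$. On $\mathbb R^2$ let $F(z)$ be $\ln|z|/\ln r$ truncated to
$[0,1]$, with $F(0)=0$. Put $f_x(v)=F(z)$, where $z$ is a shortest representative of
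$\Phi(v)-\Phi(x)$ modulo $LP\mathbb Z^2$. Properties (1) and (2) are immediate.

Let $\xi=d\Phi(e)$, so that $|\xi|\leq1$. Since $r=o(L)$, the sum over $y$ in (3) equals
$\sum_z(F(z+\xi)-F(z))^2$ for large $L$, where $z$ runs over a translate of $P\mathbb Z^2$.
The terms with $|z|>r+1$ vanish, and those with $|z|<2$ contribute $O((\ln r)^{-2})$.
For the remaining terms,
\[ |F(z+\xi)-F(z)|\leq\frac{\big|\ln|z+\xi|-\ln|z|\big|}{\ln r}
\leq\frac1{\ln r}\Big(\frac{|\langle z,\xi\rangle|}{|z|^2}+O(|z|^{-2})\Big). \]
The gradient of $\langle z,\xi\rangle^2/|z|^4$ is $O(|z|^{-3})$.
We may therefore replace its lattice sum by an integral with an error $O(1)$. This gives the bound
\[ \frac1{(\ln r)^2}\Big(\frac1a\int_{2\leq|z|\leq r+1}\frac{\langle z,\xi\rangle^2}{|z|^4}\,dz+O(1)\Big)
=\frac{\pi|\xi|^2+o(1)}{a\ln r}. \]
Since $\ln r=(1+o(1))\ln L$, property (3) follows.
\end{proof}

For a strictly positive conductance $c$ on $E^{(o)}$, define a symmetric matrix $\Sigma_c$ by
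\[ \langle k,\Sigma_ck\rangle=\min_{\zeta:V^{(o)}\to\mathbb R}\ \sum_{e\in E^{(o)}}c(e)
\big(\langle k,\hat\theta(e)\rangle+d\zeta(e)\big)^2\qquad(k\in\mathbb R^2). \]
This is the quadratic form behind the standard realization of Kotani and Sunada \cite{KS}.
It is positive definite. Indeed, if the minimum is zero, then $\langle k,y\rangle+\zeta(u)$ is
constant on $G_\infty$, and so $k=0$.

\begin{lemma}\label{albanese}
For every $0<\epsilon<1$ there is a strictly positive $c$ on $E^{(o)}$ with $|c|=1$ and
$2a\sqrt{\det\Sigma_c}\geq1-\epsilon$.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the set of pairs $(P,\varphi)$ such that $P$ is symmetric and positive definite
with $\det P\geq1$. This set is convex.
By the definition of $a$ and scaling, $\max_e|d\Phi(e)|^2\geq1/a$ on $\mathcal P$.
The function $\sum_ec(e)|d\Phi(e)|^2$ is linear in $c$ and convex on $\mathcal P$.
By Sion's minimax theorem \cite{Si}, there is $c\geq0$ with $|c|=1$ for which it is at least $1/a$
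on all of $\mathcal P$.

Replace $c$ by $(1-\epsilon)c+\epsilon/|E^{(o)}|$. The function is then at least $(1-\epsilon)/a$.
Its minimum over $\varphi$ is $\mathrm{Tr}(P\Sigma_cP)$.
For $P=(\det\Sigma_c)^{1/4}\Sigma_c^{-1/2}$, this trace equals $2\sqrt{\det\Sigma_c}$.
\end{proof}

\subsection{Spectrum}
Fix $0<\epsilon\leq1/2$ and a conductance $c$ from Lemma~\ref{albanese}, and lift it to $G_L$.
We write $\Sigma=\Sigma_c$ and $\cE=\cE_c$. Note that $\sum_vm(v)=2L^2$.
From now on the implied constants may depend on $c$.

For $k\in(2\pi/L)\mathbb Z^2\cap(-\pi,\pi]^2$ put
$\hat h(k,u)=L^{-1}\sum_yh(y,u)e^{-\ii\langle k,y\rangle}$. Parseval's identity gives
\begin{equation}\label{parseval}
\begin{split}
\cE(h)&=\sum_k\cE_k(\hat h(k,\cdot)),\\
\cE_k(z)&=\sum_{e\in E^{(o)}}c(e)\big|e^{\ii\langle k,\hat\theta(e)\rangle}z(t(e))-z(o(e))\big|^2 .
\end{split}
\end{equation}
After multiplication of $z$ by $\sqrt m$, this is the quadratic form of $I-T_k$, where $T_k$ is the
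twisted discriminant on $G^{(o)}$ used in \cite{HKSS}.
Its behaviour for small $k$ is classical \cite{KSS}. We prove the estimate that we need.

\begin{lemma}\label{green}
Let $h$ be a real function on $G_L$, let $x=(y_0,u)$, and put $\bar h=L^{-2}\sum_yh(y,u)$. Then
\begin{align}
|h(x)-\bar h|^2&\leq\Big(\frac{\ln L}{2\pi\sqrt{\det\Sigma}}+O(1)\Big)\cE(h),\label{point}\\
\|h-\bar h\|_m^2&\leq O(L^2)\,\cE(h).\label{poincare}
\end{align}
\end{lemma}
\begin{proof}
We claim that for all nonzero $k\in[-\pi,\pi]^2$, all $u\in V^{(o)}$ and all $z$,
\begin{equation}\label{fibre}
|z(u)|^2\leq b(k)\,\cE_k(z),\qquad b(k)=\frac1{\langle k,\Sigma k\rangle}+\frac{C_0}{|k|},
\end{equation}
with a constant $C_0$.
If $\cE_k(z)=0$, then $e^{\ii\langle k,y\rangle}z(u)$ is constant on $G_\infty$, which forces $z=0$.
So $\cE_k$ is positive definite, and compactness proves the claim away from $k=0$.

For small $k$, let $z$ minimize $\cE_k$ subject to $z(u)=1$.
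Then $\cE_k(z)\leq\cE_k(1)=O(|k|^2)$. Following a spanning tree from $u$, we find $z=1+\zeta$ with
$\zeta=O(|k|)$. Hence
\[ \mathrm{Im}\big(e^{\ii\langle k,\hat\theta(e)\rangle}z(t(e))-z(o(e))\big)
=\langle k,\hat\theta(e)\rangle+d(\mathrm{Im}\,\zeta)(e)+O(|k|^2). \]
By the definition of $\Sigma$, we get $\cE_k(z)\geq\langle k,\Sigma k\rangle-O(|k|^3)$.
This proves Eq.~(\ref{fibre}).

Now $h(x)-\bar h=L^{-1}\sum_{k\neq0}e^{\ii\langle k,y_0\rangle}\hat h(k,u)$.
By Eqs.~(\ref{parseval}) and (\ref{fibre}) and the Cauchy--Schwarz inequality, its square is at most
$L^{-2}\sum_{k\neq0}b(k)$ times $\cE(h)$. Comparison with an integral gives
\[ \frac1{L^2}\sum_{k\neq0}b(k)=\frac1{4\pi^2}\cdot\frac{2\pi\ln L}{\sqrt{\det\Sigma}}+O(1), \]
and Eq.~(\ref{point}) follows.

For Eq.~(\ref{poincare}) we use, for each $u'\in V^{(o)}$,
\[ \sum_y|h(y,u')-\bar h|^2=|\hat h(0,u')-\hat h(0,u)|^2+\sum_{k\neq0}|\hat h(k,u')|^2 . \]
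The first term is $O(\cE_0(\hat h(0,\cdot)))$ because $G^{(o)}$ is connected.
For the sum we apply Eq.~(\ref{fibre}) with $b(k)=O(L^2)$.
\end{proof}

Let $\Psi_*(e)=\sqrt{c(e)/(2L^2)}$ be the stationary state of the unmarked Szegedy walk on $G_L$,
without the half-edge. For a vertex $x$, let $\Pi_{B}$ be the projection onto the arcs whose origin
lies in $B(x,r')$.

\begin{proposition}\label{principal}
For $M=\{x\}$, the quantities of Proposition~\ref{map}~(2) satisfy the following.
\begin{enumerate}
\item $(\sqrt{1-\epsilon}-o(1))\lambda_L\leq\phi\leq(1+o(1))\lambda_L$.
\item $\|\rho-\Psi_*\|=o(1)$.
\item $\|\Pi_B\gamma\|^2\geq1-2\epsilon-o(1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $h_*$ be the constant function $(2L^2)^{-1/2}$, which has $\|h_*\|_m=1$, and put $g=h_*f_x$.
By Lemma~\ref{cutoff}~(1), $g(x)=0$ and $\|g-h_*\|_m=o(1)$.
By Lemma~\ref{cutoff}~(2) and (3), the sum of $df_x(e)^2$ over the translates of any one edge is at
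most $(1+o(1))L^2\lambda_L^2$. Since $c$ has total mass one on $E^{(o)}$, we obtain
\begin{equation}\label{nuupper}
\cE(g)\leq(1+o(1))\frac{\lambda_L^2}2,\qquad\text{and so}\qquad\nu\leq(1+o(1))\frac{\lambda_L^2}2 .
\end{equation}

Equation~(\ref{poincare}) now gives $\|h-\bar h\|_m^2=O(1/\ln L)$.
As $h\geq0$ and $\|h\|_m=1$, it follows that $\bar h=(1+o(1))h_*$ and $\|h-h_*\|_m=o(1)$.
This is (2), since $\|\rho-\Psi_*\|=\|h-h_*\|_m$.

Next we insert $h(x)=0$ into Eq.~(\ref{point}) and use Lemma~\ref{albanese}:
\begin{equation}\label{nulower}
\nu\geq(1-o(1))\frac{2\pi\sqrt{\det\Sigma}}{2L^2\ln L}\geq(1-\epsilon-o(1))\frac{\lambda_L^2}2 .
\end{equation}
Because $\phi=(1+o(1))\sqrt{2\nu}$, Eqs.~(\ref{nuupper}) and (\ref{nulower}) prove (1).

Finally, $h$ is a minimizer and $g(x)=0$. So the bilinear form of $\cE$ satisfies
$\cE(h,g)=\nu\langle h,g\rangle_m=(1+o(1))\nu$. Hence
\[ \cE(h-g)=\cE(g)-\nu+o(\nu)\leq\Big(\frac1{1-\epsilon}-1+o(1)\Big)\nu\leq(2\epsilon+o(1))\nu . \]
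On an arc with origin outside $B(x,r')$ we have $dg=0$.
Thus $\|(I-\Pi_B)\gamma\|^2\leq\cE(h-g)/\nu$, which proves (3).
\end{proof}

\subsection{Asymptotics of the optimal time}
For $0<p<1$, let $Q_p(G_L)$ be the least number of steps of a local algorithm, starting from a given
vertex, that outputs $x$ with probability at least $p$ whenever $M=\{x\}$.

\begin{theorem}\label{sharp}
For every two-dimensional crystal lattice and every fixed $0<p<1$,
\[ Q_p(G_L)=\big(\arcsin\sqrt p+o(1)\big)\sqrt{\frac{\alpha N\ln N}{2\pi}}\qquad(L\to\infty). \]
\end{theorem}
\begin{proof}
By Eq.~(\ref{scales}), we must show that $\lambda_LQ_p(G_L)\to\arcsin\sqrt p$.

\emph{Lower bound.}
Take an algorithm with $n$ steps and success probability at least $p$.
Fix $u\in V^{(o)}$. Use the test family $(L^{-2},\{x\},f_x)$ of Lemma~\ref{cutoff}, with $x$ running
over the $L^2$ vertices $(y,u)$. Its slope is at most $(1+o(1))\lambda_L$.
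For each vertex $v$, only a fraction $O(r^2/L^2)=o(1)$ of these $x$ have $f_x(v)\neq1$.
Therefore $\|\mathbf X_0-\mathbf Y_0\|=o(1)$, and $\|\mathbf X_j\|=1-o(1)$ uniformly in $j$.

For nonzero vectors put
\[ \angle(\mathbf X,\mathbf Y)=\arccos\frac{\mathrm{Re}\langle\mathbf X,\mathbf Y\rangle}
{\|\mathbf X\|\,\|\mathbf Y\|}. \]
This angle satisfies the triangle inequality and is invariant under unitaries.
If $\|\mathbf X-\mathbf Y\|\leq\delta<\|\mathbf X\|$, then it is at most $\arcsin(\delta/\|\mathbf X\|)$.
Proposition~\ref{compare} with $\kappa=1$ thus gives
\begin{equation}\label{angleupper}
\angle(\mathbf X_n,\mathbf Y_n)\leq o(1)+(1+o(1))\,n\lambda_L .
\end{equation}
Let $\Pi^{(x)}$ be the projection for the output $x$, and let $\Pi=\bigoplus_x\Pi^{(x)}$.
The $\Pi^{(x)}$ are on-site and mutually orthogonal, so
\[ \|\Pi\mathbf Y_n\|^2\geq p,\qquad
\|\Pi\mathbf X_n\|^2\leq L^{-2}\sum_x\|\Pi^{(x)}\Psi_n^\emptyset\|^2\leq L^{-2}. \]
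The angle between a vector $\mathbf Z$ and $\ker\Pi$ is $\arcsin(\|\Pi\mathbf Z\|/\|\mathbf Z\|)$.
Hence $\angle(\mathbf X_n,\mathbf Y_n)\geq\arcsin\sqrt p-o(1)$.
With Eq.~(\ref{angleupper}), this gives $n\lambda_L\geq\arcsin\sqrt p-o(1)$.

\emph{Upper bound.}
Fix $\beta$ with $\arcsin\sqrt p<\beta<\pi/2$. Choose $\epsilon$ so small that
\[ p':=(1-2\epsilon)\sin^2(\sqrt{1-\epsilon}\,\beta)>p , \]
and take $c$ as in the previous subsection. The algorithm has three stages.

In the first stage it prepares $\Psi_*$, ignoring the marks.
Give each vertex one extra resting state, which is fixed by the shift, and take a breadth-first
spanning tree rooted at $s$. At time $j$, each vertex of depth $j$ splits the amplitude it has
received between its resting state and the arcs to its children.
The squared amplitudes are chosen proportional to its own mass $m(v)$ and to the total masses of
the children's subtrees. The shift is then applied.
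After $O(L)$ steps every resting state has amplitude $\sqrt{m(v)/(2L^2)}$, and one more coin
produces $\Psi_*$.

In the second stage it applies $U^n$ with $n=\lceil\beta/\lambda_L\rceil$ and measures the position $v$.
We have $\|\Pi_B\Psi_*\|=o(1)$. Equation~(\ref{rotation}) and Proposition~\ref{principal} give
\[ \|\Pi_BU^n\Psi_*\|^2\geq\sin^2(n\phi)\,\|\Pi_B\gamma\|^2-o(1)\geq p'-o(1). \]
So $x\in B(v,r')$ with probability at least $p'-o(1)$.

In the third stage it inspects $v$ and then searches $X=B(v,r')\smallsetminus\{v\}$.
Since balls grow quadratically, the packing numbers of $X$ satisfy $n_l=O(r^2/4^l)$ for $2^l\leq2r'$.
By Propositions~\ref{upper} and \ref{chaining}, a marked vertex in any prescribed subset of $X$ can
be detected from $v$ in $O(r\ln L)$ steps, all other vertices being treated as unmarked.
Returning to $v$ afterwards at most doubles this cost.
Number the points of $X$ with $O(\ln L)$ bits, and determine each bit of $x$ by the majority of
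$O(\ln L)$ such tests. If $x\in X$, this identifies $x$ with probability $1-o(1)$.
The stage takes $O(r(\ln L)^3)=o(L)$ steps.

For large $L$ the success probability exceeds $p$, and the total number of steps is
$\beta/\lambda_L+O(L)=(\beta+o(1))/\lambda_L$. Letting $\beta$ decrease to $\arcsin\sqrt p$
completes the proof.
\end{proof}

Letting $p$ tend to one slowly with $L$, we obtain the following.

\begin{corollary}\label{certain}
A unique marked vertex of $G_L$ can be found with probability $1-o(1)$ in
$(1+o(1))\sqrt{(\pi\alpha/8)N\ln N}$ steps. No local algorithm with success probability $1-o(1)$ has
a smaller leading constant.
\end{corollary}

\begin{remark}
The constant is for C-local moves, with coins free of charge.
For Z-local and H-local moves the same proof gives the lower bound divided by $\kappa$.
We do not determine the sharp constant for those moves.
\end{remark}

\section{Examples}
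We first evaluate $\alpha$ for the three regular tilings.
In each case the constant conductance satisfies $2a\sqrt{\det\Sigma_c}=1$.
So the second stage of the optimal algorithm is the ordinary Grover walk with the coin $-I$ at the
marked vertex. We then turn to two classes of graphs that need not be lattices.

\subsection{Square lattice}
The quotient has one vertex and two loops, with $\hat\theta=(1,0)$ and $(0,1)$.
The columns of $P$ have length at most one, so $a=\alpha=1$.
For $c=1/2$ we have $\Sigma_c=I/2$. The time in Corollary~\ref{certain} is asymptotic to
\[ \sqrt{\frac\pi8\,N\ln N}\approx0.627\sqrt{N\ln N}. \]

\subsection{Triangular lattice}
Add a third loop with $\hat\theta=(1,1)$.
Then $|\det P|$ is twice the area of a triangle with sides of length at most one, so
$a=\alpha=\sqrt3/2$. For $c=1/3$,
\[ \Sigma_c=\frac13\begin{bmatrix}2&1\\1&2\end{bmatrix},\qquad\sqrt{\det\Sigma_c}=\frac1{\sqrt3}. \]
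The optimal time is asymptotic to $\sqrt{(\sqrt3\pi/16)N\ln N}\approx0.583\sqrt{N\ln N}$.

\subsection{Hexagonal lattice}
The quotient has two vertices joined by three edges, with $\hat\theta=(0,0)$, $(1,0)$ and $(0,1)$.
The three edge vectors are points of the unit disc, and $|\det P|$ is twice the area of the triangle
that they span. Hence $a=3\sqrt3/2$ and $\alpha=3\sqrt3/4$. For $c=1/3$,
\[ \Sigma_c=\frac19\begin{bmatrix}2&-1\\-1&2\end{bmatrix},\qquad\sqrt{\det\Sigma_c}=\frac1{3\sqrt3}. \]
The optimal time is asymptotic to $\sqrt{(3\sqrt3\pi/32)N\ln N}\approx0.714\sqrt{N\ln N}$.

\subsection{Edge-transitive graphs}
Let $R_{\max}$ be the largest resistance between two vertices when every edge has conductance one.
The largest commute time of the simple random walk is $2|E|R_{\max}$ \cite{CRRST}.

\begin{corollary}
If $G$ is edge-transitive, then $Q(G,s)=\Theta(\sqrt{|E|R_{\max}})$ with absolute constants.
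\end{corollary}
\begin{proof}
The constant conductance gives $\cR(G,s)\leq|E|R_{\max}$.
Conversely, let $c$ be optimal. The triangle inequality for resistances gives
$R_c(u,v)\leq2\cR(G,s)$ for all $u,v$.
Since $1/R_c(u,v)$ is concave in $c$, these inequalities persist when $c$ is averaged over
$\mathrm{Aut}(G)$. The average is the constant $1/|E|$, so $|E|R_{\max}\leq2\cR(G,s)$.
Now apply Theorem~\ref{main}.
\end{proof}

\subsection{Irregular graphs of a given dimension}
As in \cite{AA}, say that $G$ has dimension $d$ if $|B(v,r)|\geq\min\{Kr^d,N\}$ for all $v$ and all
integers $r\geq1$, where $K>0$ is fixed.
The upper bounds given there exceed $\sqrt N$ by a polylogarithmic factor for $d>2$, and by a larger
factor for $d=2$. Theorem~\ref{main} gives the exact worst-case orders.

\begin{corollary}
If $G$ has dimension $d>2$, then $Q(G,s)=\Theta(\sqrt N)$.
If $G$ has dimension $2$, then $Q(G,s)=O(\sqrt N\log N)$, and this order is attained by trees of
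maximal degree four.
\end{corollary}
\begin{proof}
Packing disjoint balls shows that the diameter is $O(N^{1/d})$ and that $n_l=O(1+N2^{-ld})$.
Proposition~\ref{chaining} gives both upper bounds.
The test family of the functions $1-\delta_x$, $x\neq s$, with equal weights shows that
$\cR(G,s)\geq(N-1)/2$ for every graph.

For the last claim let $Y_0$ be a single edge with an end $s$.
Obtain $Y_{q+1}$ from $Y_q$ by subdividing every edge and attaching two pendant edges at each new
midpoint. Then $Y_q$ has $N=4^q+1$ vertices.
Each edge of $Y_{q-l}$ develops into a copy of $Y_l$ in $Y_q$.
By induction this copy has diameter $2^l$. Hence $|B(v,2^l)|\geq4^l$ for $l\leq q$, and $Y_q$ has
dimension $2$ with $K=1/4$.

Let $N_e$ be the number of vertices that the edge $e$ separates from $s$. For $|c|=1$,
\[ \max_xR_c(s,\{x\})\geq4^{-q}\sum_e\frac{N_e}{c(e)}\geq4^{-q}\Big(\sum_e\sqrt{N_e}\Big)^2 . \]
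For $1\leq l\leq q-1$, the step that produces $Y_{q-l}$ creates $2\cdot4^{q-l-1}$ pendant edges.
In $Y_q$ each of them has been subdivided into a path of $2^l$ edges, and all these paths are
edge-disjoint. The $2^{l-1}$ edges in the half of such a path nearer to $s$ have $N_e\geq4^{l-1}$.
Therefore $\sum_e\sqrt{N_e}\geq(q-1)4^q/8$.
This gives $\sqrt{\cR(Y_q,s)}\geq(q-1)2^q/8$, which is of order $\sqrt N\log N$.
\end{proof}

\end{document}
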